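# A priori bounds and the weak coupling limit for the generalized parabolic Anderson model in the critical dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the equation $(\partial_t-\Delta)u=b(u)+g\,\sigma(u)\cdot\xi$ on the four-dimensional torus, where spatial white noise $\xi$ is scaling critical. The equation is discretized at mesh $\varepsilon$, the coupling is $g=\lambda|\log\varepsilon|^{-1/2}$, and the random force $\sigma(u)\cdot\xi$ is stationary in $u$. For small $\lambda$ and well-prepared initial data we prove a priori bounds that are uniform in $\varepsilon$. We also show that the solution converges to that of a deterministic reaction–diffusion equation, slowed down by the factor $(1-3\lambda^2/8\pi^2)^{1/3}$. The proof combines the comparison principle with the log-concavity of the law of the linearized operator at a stationary solution. It uses no diagrammatic expansion.

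**Contents.** 1. Introduction. 2. Proof of the main theorem. A. Technical elliptic lemma.

## 1 Introduction

This paper concerns the generalized parabolic Anderson model
$$(\partial_t-\Delta)u=b(u)+g\sum_{i=1}^{\ell}\sigma_i(u)\xi_i,\qquad g=\frac{\lambda}{\sqrt{\log(1/\varepsilon)}},\tag{1.1}$$
on the discrete torus $\Lambda=(\varepsilon\mathbb Z/\mathbb Z)^4\subset\mathbb T^4$, with $1/\varepsilon\in\mathbb N$. Here $\Delta$ is the nearest-neighbour Laplacian and $\ell\in\mathbb N\cup\{\infty\}$. The $\xi_i(x)$ are independent centred Gaussians of variance $\varepsilon^{-4}$. The drift $b$ is smooth with $b'$ and $b''$ bounded, for example $b(u)=-m^2u$ with $m\ge0$. The map $\sigma:\mathbb R\to\ell^2$ is smooth, and we assume that
$$\sigma(a)\cdot\sigma(a')\ \text{ depends only on } a-a',\qquad |\sigma'|=1.\tag{1.2}$$
The second condition only normalizes $\lambda$.

Thus $f(x,u):=\sigma(u)\cdot\xi(x)$ is an arbitrary non-constant, smooth, centred Gaussian force that is white in $x$ and stationary in $u$. Examples are the random-phase sine-Gordon model, $\sigma=(\cos,\sin)$, and the quenched Edwards–Wilkinson equation. Since $\sigma\cdot\sigma'=0$, the usual first counterterm vanishes. We shall see that no other is needed.

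White noise in dimension four has scaling exponent $-2$. This is exactly the value at which the subcritical solution theories stop. The results closest to ours are the following.

1. Global bounds in part of the subcritical regime were obtained in [CFW, SZZ]. Esquivel and Schwarzfischer [ES] covered every regularity above $-2$ by comparison with the solutions issued from constants. See [SS] for the generalized KPZ equation.
2. At criticality, Gabriel and Rosati [GR] analysed the linear elliptic Anderson model term by term. Deng and Shen [DS] proved Gaussian fluctuations of its Green's function for small $\lambda$, by an expansion to order $|\log\varepsilon|$. They leave both parabolic and nonlinear equations to future work.
3. Weak coupling limits of nonlinear critical equations have been obtained for noise that is white in time, using martingales [DG] or an explicit Gaussian invariant measure [CGT]. Neither tool is available for (1.1).

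We describe the solution through a stationary problem. Put $A=1-\Delta$ and $G=A^{-1}$. For $h:\Lambda\to\mathbb R$, let $\Phi[h]$ be a measurably chosen minimizer of
$$U\mapsto\varepsilon^4\sum_x\Big(\tfrac12(U-h)\,A(U-h)-g\int_0^{U(x)}f(x,s)\,ds\Big).$$
Then $U=\Phi[h]$ solves
$$A(U-h)=g f(\cdot,U).\tag{1.3}$$
For constants $a$ we write $\Phi(x,a)=\Phi[a](x)$. With $\mathcal N$ a standard Gaussian, set
$$\tau=\frac{\lambda^2}{8\pi^2},\qquad \eta=(1-3\tau)^{-1/3},\qquad \bar b(a)=\mathbb E\,b\big(a+|\sigma|\sqrt\tau\,\mathcal N\big).$$
Integrals, inner products and norms on $\Lambda$ refer to the normalized counting measure. "With high probability" means with probability tending to one as $\varepsilon\to0$.

**Theorem 1.1.** *There is an absolute constant $\lambda_0>0$ such that the following holds for $0<\lambda\le\lambda_0$. Let $v_0\in C(\mathbb T^4)$, and let $u^\varepsilon$ solve (1.1) with $u^\varepsilon(0,x)=\Phi(x,v_0(x))$. Let $v$ solve*
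$$\partial_tv=\Big(1-\frac{3\lambda^2}{8\pi^2}\Big)^{1/3}\big(\Delta v+\bar b(v)\big)\quad\text{on }\mathbb T^4,\qquad v(0)=v_0.\tag{1.4}$$
*Fix $T<\infty$.*

1. *For every $\kappa>0$, with high probability,*
$$\Phi(x,v(t,x)-\kappa)\le u^\varepsilon(t,x)\le\Phi(x,v(t,x)+\kappa)\qquad\text{for all }t\le T,\ x\in\Lambda.\tag{1.5}$$
2. *For every smooth $k$ and every $1\le q<\infty$, in probability and uniformly in $t\le T$,*
$$\langle u^\varepsilon(t)-v(t),k\rangle\to0,\qquad \|u^\varepsilon(t)-v(t)\|_q\to|\sigma|\sqrt\tau\,(\mathbb E|\mathcal N|^q)^{1/q}.\tag{1.6}$$

**Remark 1.2.** The friction coefficient $\eta$ is the one predicted by the functional renormalization group [Fi, NSTL, NF]. Before the force correlator develops a cusp, the one-loop flow for its curvature $d$ and for the friction is $\partial_\tau d=3d^2$, $\partial_\tau\log\eta=d$. The exponent $1/3$ is also that of four-dimensional loop-erased random walk; see [WF] for the connection. To our knowledge, Theorem 1.1 is the first rigorous derivation of this friction law, and the first scaling limit of (1.1) at criticality with nonlinear $\sigma$.

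The proof has two steps. The first shows that the stationary solutions foliate $\Lambda\times\mathbb R$ over a large range of heights, and identifies $\eta$. We write $X\rightharpoonup\bar X$ if $\langle X,k\rangle\to\int_{\mathbb T^4}\bar Xk$ in probability for every smooth $k$.

**Lemma 1.3.** *Let $\lambda\le\lambda_0$ and $h\in C^\infty(\mathbb T^4)$.*

1. *With high probability, for every $|a|\le1/\varepsilon$, the function $\Phi[h+a]$ is the only solution of (1.3) with datum $h+a$. It is smooth in $a$, and $\psi[h+a]:=\partial_a\Phi[h+a]$ is positive.*
2. *The law of $\Phi[h]-h$ is at total variation distance $o(1)$ from that of $g|\sigma|G\xi_1$. Moreover $\psi[h]\rightharpoonup1$ and $\psi[h]^2\rightharpoonup\eta$.*
3. *For all $M,\kappa>0$, with high probability, for all $x\in\Lambda$ and $|a|\le M$,*
$$\Phi(x,h(x)+a-\kappa)\le\Phi[h+a](x)\le\Phi(x,h(x)+a+\kappa).$$

By the Kac–Rice formula, the potential in the linearization of (1.3) at a stable solution is a white noise weighted by a determinant. This determinant is familiar from [PS, FL]. We use that it is log-concave on positive matrices. Gaussian concentration then closes a bootstrap for the BMO norm of $\log\psi$, on all scales at once.

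The second step bends the foliation into sub- and supersolutions.

**Proposition 1.4.** *Let $\lambda\le\lambda_0$, $h\in C^\infty(\mathbb T^4)$, $\nu\in\mathbb R$ and $T,\kappa>0$. With high probability there are functions $V^\pm$ on $[-T,T]\times\Lambda$, smooth in time, such that*
$$\Phi(x,h(x)+\nu t-\kappa)\le V^\pm(t,x)\le\Phi(x,h(x)+\nu t+\kappa)$$
*and*
$$\pm\Big[(\partial_t-\Delta)V^\pm-b(V^\pm)-gf(\cdot,V^\pm)-\big(\eta\nu-\Delta h-\bar b(h+\nu t)\big)\Big]\ge-\kappa.$$

The idea of obtaining barriers by moving the parameter of a family of solutions is taken from [ES]. Theorem 1.1 follows from Proposition 1.4 by perturbed test functions [Ev] and half-relaxed limits [BP].

**Remark 1.5.** As in [DS], the coupling is small, and we do not determine the optimal $\lambda_0$. The proof uses both (1.2) and the lattice regularization. The initial data are modelled on $\Phi$. They converge weakly to $v_0$, but we do not treat the initial layer produced by deterministic data. Finally, letting $q\to\infty$ in (1.6) shows that the $L^\infty$ bounds of the subcritical theory fail here. The estimate (1.5) replaces them.

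## 2 Proof of the main theorem

Write $N=\log(1/\varepsilon)$. Let $\nabla$ be the forward difference gradient and $D\varphi=(\varphi,\nabla\varphi)$, so that $A=D^*D$. Kernels are taken with respect to the normalized counting measure. We use the discrete Sobolev, Poincaré and Morrey inequalities, and the standard facts
$$|\nabla^jG(x)|\lesssim(\varepsilon+|x|)^{-2-j}\quad(j\le3),\qquad g^2\int G^2\to\tau.$$

Let $\rho_Q$ denote the mean of $\rho$ on a cube $Q\subset\Lambda$, and put
$$\|\rho\|_*=\max\Big\{|\rho_\Lambda|,\ \sup_Q|\rho-\rho_Q|_Q\Big\}.$$
For cubes $Q\subset Q'$ with sides $\varrho\le\varrho'$, the standard BMO estimates are
$$|\rho_Q-\rho_{Q'}|\lesssim\|\rho\|_*\log(2\varrho'/\varrho),\qquad\big(e^{c|\rho-\rho_Q|/\|\rho\|_*}\big)_Q\le2.\tag{2.1}$$
The second is the John–Nirenberg inequality. For $\psi=e^\rho$ define
$$\mathcal L\varphi=\nabla^*(\mathsf c\nabla\varphi)+\psi\varphi,\qquad \mathsf c_i(x)=\psi(x)\psi(x+\varepsilon e_i).\tag{2.2}$$

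We fix a small absolute constant $\delta$ for which Lemma A.1 holds. Only finitely many integrability exponents occur below, all absolute. By (2.1) we may therefore assume that $\|\psi^{\pm1}\|_q\lesssim1$ for each of them whenever $\|\rho\|_*\le4\delta$. We then choose a large absolute constant $K$, and finally $\lambda_0$. Throughout, $\varepsilon$ is small in terms of all fixed data.

### 2.1 A tilted Gaussian measure

For a potential $W:\Lambda\to\mathbb R$ with $H:=A-W>0$, set
$$\Gamma=H^{-1},\qquad\psi=\Gamma1,\qquad\rho=\log\psi.$$
The kernel of $\Gamma$ is positive, because $H$ is irreducible with nonpositive off-diagonal entries. A direct computation gives $\psi H(\psi\varphi)=\mathcal L\varphi$. This identity also shows that every $\rho$ arises in this way, from $W=(A\psi-1)/\psi$. Hence
$$\mathcal G(s)=\{W:H>0,\ \|\rho\|_*\le s\}$$
is a compact subset of $\{H>0\}$.

A variation $\dot W$ produces $H\dot\psi=\dot W\psi$, that is, $\mathcal L\dot\rho=\psi^2\dot W$. By (A.4), on $\mathcal G(4\delta)$,
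$$\|\dot\rho\|_*+N^{-1/2}\|\dot\rho\|_\infty\lesssim\|\dot W\|_2.\tag{2.3}$$
So the function $\mathfrak b(W)=\min(\|\rho\|_*,4\delta)$, extended by $4\delta$ outside $\{H>0\}$, is Lipschitz on $L^2(\Lambda)$ with an absolute constant.

In particular, if $W\in\mathcal G(3\delta)$ and $\|\dot W\|_2\le c$, then $H-\dot W>0$. Taking $\dot W=c\varphi^2/\|\varphi\|_4^2$ gives $\langle\varphi,H\varphi\rangle\ge c\|\varphi\|_4^2$. Therefore
$$\|\Gamma k\|_4\lesssim\|k\|_{4/3}\qquad\text{on }\mathcal G(3\delta).\tag{2.4}$$

Let $E\subset\ell^2$ be the span of $\sigma(0),\dots,\sigma^{(4)}(0)$. Let $\gamma$ be the standard Gaussian measure on $L^2(\Lambda;E)$. For $\zeta$ in this space put $W=g\,\sigma'(0)\cdot\zeta$, and define the probability measure
$$\mu(d\zeta)=\frac1{\mathcal Z}\,\frac{\det H}{\det A}\,\mathbf 1_{H>0}\,\gamma(d\zeta).$$
Under $\mu$, the components of $\zeta$ orthogonal to $\sigma'(0)$ remain white noises independent of $W$. We write $\mathbf E$ for expectation under $\mu$ conditioned on $W\in\mathcal G(3\delta)$, and $[X]_q=(\mathbf E|X|^q)^{1/q}$. This law is translation invariant.

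On $\mathcal G(3\delta)$ we have $\varepsilon\le\psi\le\varepsilon^{-1}$ by (2.1), and so $\|\Gamma\|_{\infty\to\infty}\le\varepsilon^{-1}$. Consequently every observable $X(\zeta)$ used below satisfies, on this set, the crude bound
$$|X|+\|\operatorname{grad}X\|_2\le\varepsilon^{-C}(1+\|\zeta\|_2)^C.$$
Here $\operatorname{grad}$ is the gradient in $\zeta$, and $C$ is an absolute constant fixed before $K$. We call such observables *tame*. We write $\delta_xX$ for the $L^2$ gradient in $W$, evaluated at $x$.

**Lemma 2.1.** *We have $\mu(\mathcal G(2\delta)^c)=O(\varepsilon^K)$ and $\mathcal Z=1+O(\varepsilon^K)$. For tame $X$, for $\|k\|_\infty\le1$, and for the exponents $q\ge2$ in use,*
$$[X-\mathbf EX]_q\le C_q\big[\|\operatorname{grad}X\|_2\big]_q+O(\varepsilon^{10}),\tag{2.5}$$
$$\mathbf E\big[W(x)\,\Gamma k(x)\,X\big]=g^2\,\mathbf E\big[\Gamma k(x)\,\delta_xX\big]+O(\varepsilon^{10}).\tag{2.6}$$
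*Moreover, for all deterministic $k,k'$,*
$$\big[\langle k',\Gamma k\rangle-\langle k',Gk\rangle\big]_2\lesssim g\|k\|_{4/3}\|k'\|_{4/3}.\tag{2.7}$$

*Proof.* The function $\log\det$ is concave on positive matrices, so $d\mu/d\gamma$ is log-concave. By Caffarelli's theorem [Caf], such a measure is the image of $\gamma$ under a $1$-Lipschitz map. It therefore inherits Gaussian concentration and the Gaussian $L^q$ Poincaré inequalities, with dimension-free constants.

In this proof we let $g$ range over $(0,\lambda_0N^{-1/2}]$. Call $g$ *regular* if $\mu(\mathcal G(\delta))\ge1/2$.

*Step 1: consequences of regularity.* The function $\mathfrak b$ is $Cg$-Lipschitz in $\zeta$. For regular $g$, concentration gives
$$\mu(\mathcal G(2\delta)^c)\le e^{-c/g^2}\le\varepsilon^{c/\lambda_0^2}.\tag{2.8}$$
Let $\chi$ be a Lipschitz function of $\mathfrak b$ that equals $1$ for $\mathfrak b\le2\delta$ and $0$ for $\mathfrak b\ge3\delta$. The Poincaré inequality for $\chi X$, together with (2.8) and tameness, gives (2.5).

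Next, $\delta_x\det H=-\Gamma(x,x)\det H$ and $\delta_x\Gamma k(x)=\Gamma(x,x)\Gamma k(x)$. Hence
$$\delta_x\big(\det H\cdot\Gamma k(x)\big)=0.$$
Gaussian integration by parts, applied with $\chi X$, now gives (2.6).

Since $A\Gamma k=k+W\Gamma k$, the case $X=1$ yields $\mathbf E\Gamma k=Gk+O(\varepsilon^{10})$. The gradient of $\langle k',\Gamma k\rangle$ has norm $g\|\Gamma k\,\Gamma k'\|_2$. Thus (2.4) and (2.5) give (2.7) for $g=\lambda N^{-1/2}$.

*Step 2: every $g$ is regular.* Suppose that $g$ is regular. By (2.3) and (2.5), $[\rho(y)-\mathbf E\rho(y)]_2\lesssim\lambda_0$. We also have
$$\mathbf Ee^{\rho(y)}=1+O(\varepsilon^{10}),\qquad \mathbf Ee^{2\rho(y)}\lesssim1,\qquad |\mathbf E\rho(y)|\le3\delta,$$
the last two by translation invariance. Together these imply $\mathbf E|\rho(y)|\lesssim\lambda_0$.

Each of the $O(\varepsilon^{-5})$ functions $\chi|\rho_\Lambda|$ and $\chi|\rho-\rho_Q|_Q$ thus has mean $O(\lambda_0)$. Each is $Cg$-Lipschitz by (2.3). For small $\lambda_0$, concentration and a union bound give $\mu(\mathcal G(\delta))\ge3/4$.

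At fixed $\varepsilon$, the quantity $\mu(\mathcal G(\delta))$ is continuous in $g$ and tends to $1$ as $g\to0$. We have shown that it avoids $[1/2,3/4)$. Hence every $g$ is regular.

*Step 3: the total mass.* Let $\gamma_g$ be the density of $W$ under $\gamma$. It satisfies $\partial_g\gamma_g=g\Delta_W\gamma_g$. The function $\mathcal D=\det H/\det A$ is affine in each $W(x)$, hence harmonic in $W$. Therefore
$$\partial_g\int\chi\mathcal D\gamma_g\,dW=-g\int\nabla_W\chi\cdot(\mathcal D\nabla_W\gamma_g-\gamma_g\nabla_W\mathcal D)\,dW.$$
By (2.8), the right side is at most $\varepsilon^{-C}g^{-1}e^{-c/g^2}\mathcal Z$ in absolute value. The integral on the left equals $\mathcal Z(1+O(e^{-c/g^2}))$ and tends to $1$ as $g\to0$. Integrating in $g$ gives $\mathcal Z=1+O(\varepsilon^K)$. ∎

### 2.2 The stationary solutions

To a solution $U$ of (1.3) we attach the field $\zeta(U)\in L^2(\Lambda;E)$ determined by
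$$\partial_u^jf(x,U(x))=\sigma^{(j)}(0)\cdot\zeta(x),\qquad0\le j\le4.$$
This is well defined because, by (1.2), the Gram matrix of the $\sigma^{(j)}(u)$ does not depend on $u$. The linearization of (1.3) at $U$ is the corresponding operator $H$. We call $U$ *stable* if $H>0$.

**Lemma 2.2.** *Let $h,k$ be smooth. With probability $1-O(\varepsilon^K)$, equation (1.3) with datum $h+sk+a$ has exactly one solution for all $s\in[0,1]$ and $|a|\le1/\varepsilon$. This solution is smooth in $(s,a)$, its potential lies in $\mathcal G(3\delta)$, and*
$$\partial_aU=\psi,\qquad\partial_sU=\Gamma Ak.\tag{2.9}$$
*For every deterministic datum $h$, the law of $\zeta(\Phi[h])$ is within $O(\varepsilon^K)$ of $\mu$ in total variation.*

*Proof.* We use the Kac–Rice formula [AW, Chapter 6] in the following form. Let $\Xi:\mathbb R^n\to\mathbb R^n$ be a smooth Gaussian field with nondegenerate one-point laws. Then its zeros are almost surely nondegenerate. For a continuous, jointly Gaussian mark $\zeta$ and measurable $F\ge0$,
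$$\mathbb E\sum_{\Xi(U)=0}F(\zeta(U))=\int\mathbb E\big[F(\zeta(U))\,|\det\Xi'(U)|\ \big|\ \Xi(U)=0\big]\,p_{\Xi(U)}(0)\,dU,$$
where $p_{\Xi(U)}$ is the density of $\Xi(U)$.

Take $\Xi(U)=A(U-h)-gf(\cdot,U)$. For deterministic $U$, the field $\zeta(U)$ has law $\gamma$ by stationarity. Substituting $z=A(U-h)$ in the integral therefore gives
$$\mathbb E\sum_{U\text{ stable}}F(\zeta(U))=\mathcal Z\int F\,d\mu.$$
The minimizer $\Phi[h]$ is almost surely stable. So the law of its mark is at most $\mathcal Z\mu$, and a second stable solution exists with probability at most $\mathcal Z-1$. With Lemma 2.1, this proves the last assertion.

Outside an event of superpolynomially small probability,
$$|\partial_u^jf(x,u)|\le\varepsilon^{-3}(1+|u|)^{1/2}\qquad\text{for all }x,\ u\text{ and }j\le4.$$
The maximum principle then shows that, for a datum bounded by $2\varepsilon^{-8}$, every solution is within $\varepsilon^{-7}$ of that datum.

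Take a grid of mesh about $\varepsilon^{C}$ in the rectangle $0\le s\le1$, $|a|\le\varepsilon^{-8}$. We apply Lemma 2.1 with a larger value of $K$ and take a union bound. With probability $1-O(\varepsilon^K)$, each grid point carries exactly one stable solution, and its potential lies in $\mathcal G(2\delta)$.

Recall that $\|\Gamma\|_{\infty\to\infty}\le1/\varepsilon$. If the absolute constant $C$ is large, the implicit function theorem continues each of these solutions over a neighbourhood of the adjacent grid squares. Along the continuation $W$ changes by $o(1)$, so it stays in $\mathcal G(3\delta)$. These branches are stable. They therefore agree at grid points, and then on overlaps by local uniqueness. We obtain a smooth family $U(s,a)$, and differentiating (1.3) gives (2.9).

Finally, let $\tilde U$ be any solution at $(s,a)$ with $|a|\le1/\varepsilon$. It lies strictly between $U(s,-\varepsilon^{-8})$ and $U(s,\varepsilon^{-8})$. Let $a'$ be minimal with $U(s,a')\ge\tilde U$. At a contact point,
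$$a'-a=A\big(U(s,a')-\tilde U\big)\le0.$$
Thus $\tilde U\le U(s,a)$. The reverse inequality is symmetric. ∎

We next control $R_n:=\partial_a^n\rho$ for $n\le3$. These fields are functions of $\zeta$. Indeed, $\Phi[h+a]-\Phi[h]$ agrees to fourth order at $a=0$ with the local solution $Y(a)$ of
$$A(Y-a)=g\big(\sigma(Y)-\sigma(0)\big)\cdot\zeta,\qquad Y(0)=0.\tag{2.10}$$

**Lemma 2.3.** *For $n=1,2,3$ and all $y$, we have $[R_n(y)]_{400}\le C_\sigma$.*

*Proof.* *The mean.* Put $R_0=\rho$. On the event of Lemma 2.2 we have $\int_0^1R_n\,da=R_{n-1}|_{a=1}-R_{n-1}|_{a=0}$, and all terms are bounded by $\varepsilon^{-C}$. Up to $O(\varepsilon^K)$, the law of $\zeta$ is $\mu$ for every $a$. Taking expectations gives $\mathbf ER_n(y)=O(\varepsilon^{10})$.

*The gradient.* Vary $\zeta$ in (2.10) in a direction $\dot\zeta$ with $\|\dot\zeta\|_2\le1$. Then $\dot Y=g\psi\varphi$, where
$$\mathcal L\varphi=\psi\,\big(\sigma(Y)-\sigma(0)\big)\cdot\dot\zeta$$
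and all quantities depend on $a$. Since $\psi=\partial_aY$, we get $\dot\rho=g(\partial_a\varphi+R_1\varphi)$.

Let $\varphi_j=\partial_a^j\varphi|_{a=0}$. The key point is that $\varphi_0=0$, so that $R_{n+1}$ does not appear in
$$\dot R_n=g\Big(\varphi_{n+1}+\sum_{j=1}^n\binom njR_{n+1-j}\,\varphi_j\Big).\tag{2.11}$$
The functions $\varphi_j$ solve
$$\mathcal L\varphi_j=\psi^2\,\mathsf e_j\cdot\dot\zeta-\sum_{i=1}^{j-1}\binom ji(\partial_a^i\mathcal L)\varphi_{j-i},\qquad \mathsf e_j=\psi^{-2}\,\partial_a^j\big[\psi(\sigma(Y)-\sigma(0))\big]_{a=0}.$$

Let $B_i(x)$ be the sum, over $x$ and its neighbours, of
$$|R_i|+C_\sigma\big(1+\psi+|R_1|+\dots+|R_{i-1}|\big)^3.$$
Then $|\mathsf e_1|=1$. For $1\le i\le3$, the chain rule gives, with an absolute constant,
$$|\mathsf e_{i+1}|+\psi^{-2}|\partial_a^i\mathsf c|+\psi^{-1}|\partial_a^i\psi|\lesssim B_i.$$

In the notation of Lemma A.1, put
$$\frac1{s_j}=\frac12+\frac{j-1}{20},\qquad n_j=\sup_{\dot\zeta}\sqrt N\,\|rD\varphi_j\|_{s_j,y}\qquad(j\le4).$$
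We have $\sqrt N\|r^2\dot\zeta\|_{2,y}\le1$ and $\|r/\psi\|_{40,y}\lesssim1$. Apply (A.2), treating $(\partial_a^i\psi)\varphi_{j-i}$ as part of the source $\psi^2J$. Hölder's inequality gives
$$n_1\lesssim1,\qquad n_j\lesssim\|B_{j-1}\|_{40,y}+\sum_{i=1}^{j-1}\|B_i\|_{40,y}\,n_{j-i}.$$

By (A.3), $|\varphi_j(y)|\lesssim\sqrt N\,n_j$. Since $g\sqrt N=\lambda$, equation (2.11) yields
$$\|\operatorname{grad}R_n(y)\|_2\le C\lambda\big(|R_n(y)|+\|R_n\|_{40,y}\big)+\mathcal P_n.$$
Here $C$ is absolute. The term $\mathcal P_n$ is a polynomial in the absolute values at $y$, and in finitely many norms $\|\cdot\|_{q,y}$, of the fields $\psi,R_1,\dots,R_{n-1}$.

For $q\ge40$, translation invariance gives $[\|R_n\|_{40,y}]_q\lesssim[R_n(y)]_q$. So for small $\lambda_0$ the first term is absorbed in (2.5). This bounds $[R_n(y)]_q$ in terms of moments of order $Cq$ of $\psi,R_1,\dots,R_{n-1}$. Applying the bound for $n=1,2,3$ in turn proves the lemma. ∎

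### 2.3 The friction coefficient

As in Lawler's analysis of loop-erased random walk [La], we compute a third moment first.

**Lemma 2.4.** *As $\varepsilon\to0$, $\mathbf E\psi(0)^3\to(1-3\tau)^{-1}$ and $\mathbf E\psi(0)^2\to\eta$.*

*Proof.* Let $P_t=e^{t\Delta}$, with kernel $p_t$. For $t\in[0,1]$ put
$$\varrho=\sqrt t+\varepsilon,\qquad\omega=\varrho^{-4}(1+|x|/\varrho)^{-6},\qquad\Psi=\Psi_t=\langle p_t,\psi\rangle,\qquad I_t=\langle p_t,Gp_t\rangle.$$
We use the heat kernel bound $p_t+\varrho|\nabla p_t|\lesssim\varrho^{-4}(1+|x|/\varrho)^{-20}$. Diagonalizing $\Delta$ shows that
$$g^2\int_0^1I_t\,dt=\tfrac12g^2\int G^2+O(g^2)\to\tau/2.\tag{2.12}$$
Below, $o(1)$ denotes a bounded random variable that tends to zero in probability, uniformly in $t$.

*Step 1: local averages.* Let $q\in\{1,3\}$, and let $Q\ni x$ be a cube of side comparable to $\sqrt s+\varepsilon$. Summing (2.1) over dyadic annuli gives three facts:

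- $P_s\psi^q(x)\asymp e^{q\rho_Q}$;
- $\int\omega\,(\psi/\Psi)^{\pm6}\lesssim1$;
- the variation of $q^{-1}\log P_s\psi^q(x)$ equals $\dot\rho_Q+O(\|\dot\rho\|_*)$.

In ratios of such averages the terms $\dot\rho_Q$ cancel, up to the errors in (2.1). Hence (2.3) and (2.5) give
$$\langle p_t,\psi^3\rangle=\Psi^3\,(y_t+o(1))\tag{2.13}$$
for a deterministic $y_t\asymp1$.

Now take $s=\theta^2t$ with $\theta\in(0,1)$ fixed. The variable $\log P_s\psi^q(x)-\log P_s\psi^q(0)$ has mean zero. By the same argument, its norm $[\,\cdot\,]_2$ is at most $Cg\log(2+|x|/\theta\varrho)$. Also $P_s\psi^q(x)\le C_\theta\Psi^q(1+|x|/\varrho)^{1/4}$. Therefore
$$\mathbf E\,\Psi^{-2q}\int\omega\,\big|P_s\psi^q-P_s\psi^q(0)\big|^2\le C_\theta g^2.$$

Let $k$ be any function, possibly random, with
$$\int\omega^{-1}\big(k^2+\varrho^2|\nabla k|^2\big)\lesssim1.\tag{2.14}$$
Then $\int\omega^{-1}|k-P_sk|^2\lesssim\theta^2$. The Cauchy–Schwarz inequality gives
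$$\langle k,\psi^q\rangle=P_s\psi^q(0)\int k+\Psi^q\big(O(\theta)+C_\theta\,o(1)\big).$$
This applies in particular to $k=p_t$. Comparing the two cases, and letting $\theta\to0$ after $\varepsilon\to0$, we obtain
$$\langle k,\psi^q\rangle=\langle p_t,\psi^q\rangle\int k+\Psi^q\,o(1).\tag{2.15}$$

*Step 2: the response at scale $\varrho$.* Let $\varphi=\varrho^2\Psi\,\psi^{-1}\Gamma p_t$. Then $\mathcal L\varphi=\psi^2J$ with $J=\varrho^2\Psi p_t/\psi$, and $\|J\|_2\lesssim1$. By (A.4),
$$\|\varphi\|_*+\big\|\nabla\varphi/(\varepsilon+|x|)\big\|_2\lesssim1.$$
The weighted mean $\Psi^{-1}\int p_t\psi\varphi=\varrho^2\langle p_t,\Gamma p_t\rangle$ is bounded, by (2.4) and $\|p_t\|_{4/3}\lesssim\varrho^{-1}$. Hence $\int\omega\varphi^2\lesssim1$, and $k=p_t\varphi$ satisfies (2.14).

For $q=1$, (2.15) and (2.7) give $\int k=\varrho^2I_t+o(1)$. For $q=3$, (2.15) and (2.13) then give
$$\int p_t\,\psi^2\,\Gamma p_t=\Psi^2\big(y_tI_t+\varrho^{-2}o(1)\big).\tag{2.16}$$

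*Step 3: the flow of moments.* Let $m_q(t)=\mathbf E\Psi_t^q$ for $q=2,3$. These moments are bounded above and below. Since $A\psi=1+W\psi$,
$$\partial_t\Psi=\Psi-1-\int p_tW\psi,\qquad\delta_x\Psi=\psi(x)\,\Gamma p_t(x).$$
By (2.7), $[\Psi-1]_2\lesssim g/\varrho$. Applying (2.6) with $k=1$ and $X=\Psi^{q-1}$, and then (2.16), we find
$$m_q'=-q(q-1)\,g^2y_tI_t\,m_q+o(g^2\varrho^{-2})+O(g/\varrho).\tag{2.17}$$
The integrals of both errors over $[0,1]$ tend to zero, and $m_q(1)\to1$. Thus
$$\log m_q(0)=q(q-1)\,g^2\int_0^1y_tI_t\,dt+o(1).$$
In particular $m_3(0)=m_2(0)^3+o(1)$.

Taking expectations in (2.13) gives $y_tm_3(t)=m_3(0)+o(1)$. We insert this into (2.17) with $q=3$ and use (2.12), to obtain
$$m_3(0)=1+3\tau\,m_3(0)+o(1).$$
Both limits follow. ∎

*Proof of Lemma 1.3.* Part 1 is contained in Lemma 2.2.

For part 2, note that $\Phi[h]-h=gG(\sigma(0)\cdot\zeta)$ and $\sigma(0)\perp\sigma'(0)$. This gives the statement on the law. For $q=1,2$ and smooth $k$, the gradient of $\langle\psi^q,k\rangle$ is $O(g)$ by (2.3). So (2.5), (2.7) and Lemma 2.4 give the two weak limits.

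For part 3, monotonicity in $a$ and a finite net of values reduce the claim to $a=0$. Fix a constant $a_0$, put $k=h-a_0$, and let $U(s,a)=\Phi[a_0+sk+a]$. We work on the event of Lemma 2.2.

By (2.9), $\partial_sU=\psi\varphi$ with $\mathcal L\varphi=\psi Ak$. We apply (A.1) to this equation and to its derivative in $a$. This gives
$$\|D\varphi\|_6\le C_k,\qquad\|\partial_a\varphi\|_\infty\lesssim\|D\partial_a\varphi\|_5\le C_k\|R_1\|_{30}.$$
In particular $\varphi$ is equicontinuous in $x$.

For fixed $(s,a)$, (2.7) gives $\psi(\varphi-k)\rightharpoonup0$ and $\psi\rightharpoonup1$. Testing with nonnegative bumps of small support shows that $\|\varphi-k\|_\infty\to0$ in probability. By Lemma 2.3, $\int_{-1}^1\|\partial_a\varphi\|_\infty^2\,da$ has bounded expectation. Hence the bounded quantity $e(s)=\sup_{|a|\le1}\|\varphi-k\|_\infty$ satisfies $\int_0^1e\,ds\to0$ in probability.

Let $\kappa<1/2$, suppose that $\int_0^1e\le\kappa$, and put $\alpha(s)=\int_s^1(\kappa+e)$. At any $x$ with $|k(x)|\le\kappa$,
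$$\frac d{ds}U(s,\alpha(s))(x)=\psi(x)\big(\varphi(x)-\kappa-e(s)\big)\le0.$$
Therefore
$$\Phi[h](x)\le\Phi(x,a_0+2\kappa)\le\Phi(x,h(x)+3\kappa).$$
Finitely many choices of $a_0$ cover all $x$. The lower bound is symmetric. ∎

The Gaussian field in Lemma 1.3(2) has variance tending to $|\sigma|^2\tau$, and its covariance at any fixed positive distance is $O(g^2)$. A second moment computation thus gives, for continuous $F$ of polynomial growth,
$$F(h,\Phi[h])\rightharpoonup\mathbb E\,F\big(h,\,h+|\sigma|\sqrt\tau\,\mathcal N\big).\tag{2.18}$$

### 2.4 Barriers and comparison

*Proof of Proposition 1.4.* Put $M=(|\nu|+1)T$. For $|a|\le M+1$ write $U(x,a)=\Phi[h+a](x)$ and $\psi=\partial_aU$. Define
$$B(x)=\sup_{|a|\le M+1}\big(1+|U|+\psi+\psi^{-1}+|R_1|+|R_2|\big).$$
By Lemmas 2.2 and 2.3 and the Sobolev inequality in $a$, the norm $\|B\|_{200}$ is bounded in probability. It therefore suffices to work on the event of Lemma 2.2 intersected with $\{\|B\|_{200}\le C_1\}$, for arbitrary fixed $C_1$. Constants in this proof may depend on $C_1$ and on the fixed data.

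*Step 1: the cell problem.* Let $\beta(u)=u+b(u)$ and $\bar\beta(u)=u+\bar b(u)$, and set
$$S(x,a)=\psi\,\big[\nu(\eta-\psi)+\beta(U)-\bar\beta(h+a)\big].$$
For $w:\Lambda\to[-M-1,M+1]$, a subscript $w$ denotes evaluation at $(x,w(x))$. Let $\mathcal L_w$ be the operator (2.2) built from $\psi_w$. By (1.3),
$$\big(AU_w-gf(\cdot,U_w)\big)(x)=Ah(x)+w(x)+\varepsilon^{-2}\sum_{y\sim x}\big[U(y,w(x))-U(y,w(y))\big].$$
For any constant $a$, Taylor's formula turns this into
$$\psi_w\big(AU_w-gf(\cdot,U_w)-Ah-a\big)=\mathcal L_w(w-a)+\Theta(w),$$
where
$$\Theta(w)(x)=\psi_w(x)\sum_{y\sim x}\frac{(w(x)-w(y))^2}{\varepsilon^2}\int_0^1(1-s)\,\partial_a\psi\big(y,(1-s)w(y)+sw(x)\big)\,ds.$$

For $|a|\le M$ we shall solve
$$w=a+\mathcal T(w),\qquad\mathcal T(w):=\mathcal L_w^{-1}\big(S_w-\Theta(w)\big),\tag{2.19}$$
in the convex set $\mathcal B_a=\{w:\|D(w-a)\|_6\le\theta\}$, where $\theta$ is small. A solution of (2.19) satisfies
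$$-\Delta U_w-b(U_w)-gf(\cdot,U_w)=\nu(\eta-\psi_w)-\Delta h-\bar b(h+w)+a-w.\tag{2.20}$$

*Step 2: the operator.* A function $w\in\mathcal B_a$ oscillates by $O(\theta\varrho^{1/3})$ on a cube $Q$ of side $\varrho$. Hence
$$|\rho_w-\rho(\cdot,w_Q)|_Q\lesssim\theta\varrho^{1/3}B_Q\lesssim\theta\|B\|_{12}.$$
For small $\theta$ we therefore have $\|\rho_w\|_*\le4\delta$, and Lemma A.1 applies to $\mathcal L_w$. Writing $X=D^*(DGX)$, we obtain from (A.1) and the Hölder and Young inequalities
$$\|D\mathcal L_w^{-1}X\|_6\lesssim\|DGX\|_8\lesssim\|X\|_{14/5},\qquad\|D\mathcal L_w^{-1}X\|_5\lesssim\|DGX\|_6\lesssim\|X\|_{5/2}.\tag{2.21}$$

*Step 3: the source.* We claim that, in probability and uniformly in $|a|\le M$, $w\in\mathcal B_a$ and $\|D\dot w\|_5\le1$,
$$\|DGS_w\|_8+\big\|DG\big((\partial_aS)_w\dot w\big)\big\|_8\to0.\tag{2.22}$$

We use twice that a sequence of functions of $a$ which is bounded in $C^2$ and converges pointwise also converges in $C^1$. First apply (2.18) to a primitive of $\beta$ and differentiate in $a$. This gives $\psi\beta(U)\rightharpoonup\bar\beta(h+a)$. With Lemma 1.3(2), it follows that $S(\cdot,a)\rightharpoonup0$ for each $a$. Since $|\partial_a^jS|\lesssim B^4$ for $j\le2$, both $S$ and $\partial_aS$ then tend weakly to zero uniformly in $a$.

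The functions $w$ and $\dot w$ are bounded and equicontinuous. Freezing them on the supports of a fine partition of unity shows that $S_w$ and $(\partial_aS)_w\dot w$ tend weakly to zero, uniformly. They are also bounded in $L^8$. Their images under $DG$ therefore tend to zero in $L^2$ and are bounded in $L^\infty$. This proves (2.22).

*Step 4: the fixed point.* Let a dot denote variation in the direction $\dot w$. Up to shifts by one lattice step,
$$|\Theta(w)|\lesssim B^4|\nabla w|^2,\qquad|\dot\Theta|\lesssim B^4\big(|\nabla w||\nabla\dot w|+|\nabla w|^2\|\dot w\|_\infty\big).$$
Thus $\|\Theta(w)\|_{14/5}\lesssim\theta^2$ and $\|\dot\Theta\|_{5/2}\lesssim\theta\|D\dot w\|_5$. By (2.21) and (2.22), with high probability,
$$\|D\mathcal T(w)\|_6\le C\theta^2+o(1)\le\theta/2.$$

Next,
$$\mathcal L_w\dot{\mathcal T}=(\partial_aS)_w\dot w-\dot\Theta-\dot{\mathcal L}_w\mathcal T.$$
The last term has the form $D^*(\psi_w^2F)$ with $|F|\lesssim B^2\|\dot w\|_\infty|D\mathcal T|$, again up to shifts. So (A.1), (2.21) and (2.22) give
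$$\|D\dot{\mathcal T}\|_5\le(C\theta+o(1))\,\|D\dot w\|_5.$$

Hence (2.19) has a unique solution $w(a)$ in $\mathcal B_a$, and it lies in the interior. It is smooth in $a$ by the implicit function theorem. Differentiating (2.19) and using Morrey's inequality, we get
$$\|w(a)-a\|_\infty+\|\partial_aw(a)-1\|_\infty\lesssim\theta.$$

*Step 5: the barriers.* Choose $\nu^-<\nu<\nu^+$ close to $\nu$, and set $V^\pm(t)=U_{w(\nu^\pm t)}$. Then $\partial_tV^\pm=\nu^\pm\psi_w\,\partial_aw$. For small $\theta$ we therefore have, at every point,
$$\pm(\partial_tV^\pm-\nu\psi_w)\ge0.$$
Adding this to (2.20) cancels the term $\nu\psi_w$ and gives the differential inequality. The bounds on $V^\pm$ follow from Lemma 1.3(3). ∎

*Proof of Theorem 1.1.* Solutions exist globally at fixed $\varepsilon$, since $f$ grows sublinearly in $u$. Equation (1.1) satisfies the comparison principle on every space-time cylinder.

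It suffices to show that every sequence $\varepsilon\to0$ has a subsequence along which (1.5) almost surely holds eventually. Apply the Borel–Cantelli lemma to a countable dense set of parameters. This gives a subsequence along which, almost surely, Lemma 1.3(1) with $h=0$ holds eventually, and so does Proposition 1.4 for every $(h,\nu,T,\kappa)$. Fix such a realization.

Define $v^\varepsilon$ by $u^\varepsilon=\Phi(x,v^\varepsilon)$, with $v^\varepsilon=\pm1/\varepsilon$ when $u^\varepsilon$ is out of range. Let $v^*(t,x)$ be the upper limit of $v^\varepsilon(t',x')$ as $\varepsilon\to0$ and $(t',x')\to(t,x)$. This function is upper semicontinuous, with values in $[-\infty,\infty]$.

We first exclude upward jumps. Let $h$ be smooth. Suppose that $v^*(s,\cdot)<h$, or that $s=0$ and $v_0<h$. Choose $\nu>0$, depending only on $\|h\|_{C^2}$ and $\bar b$, such that
$$\eta\nu-\Delta h-\bar b(h+a)\ge1\qquad\text{for }|a|\le1.$$
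Comparison with $V^+$ on all of $\Lambda$ gives
$$v^*(t,\cdot)\le h+\nu(t-s)\qquad\text{for }s\le t<s+1/\nu.\tag{2.23}$$

Now let $z$ be smooth, with $z(0)>v_0$ and $\eta\partial_tz-\Delta z-\bar b(z)>0$. We claim that $v^*<z$. Otherwise there is a first time $t_0$ at which $v^*(t_0,x_0)\ge z(t_0,x_0)$ for some $x_0$. By (2.23), $t_0>0$. Applying (2.23) with $h=z(s)$ and letting $s\uparrow t_0$ shows that $v^*(t_0,\cdot)\le z(t_0,\cdot)$.

Take $\alpha>0$ small, and then $\varrho>0$ small. Set $\nu=\partial_tz(t_0,x_0)-\alpha$, and choose a smooth $h$ with
$$h(x)=z(t_0,x)+\alpha|x-x_0|^2-\alpha\varrho^2/4\qquad\text{for }|x-x_0|\le2\varrho.$$
The function $\tilde z=h+\nu(t-t_0)$ is a strict supersolution of (1.4) near the cylinder $[t_0-\varrho^2,t_0]\times\overline{B}(x_0,\varrho)$. On the parabolic boundary of this cylinder,
$$\tilde z\ge z+\alpha\varrho^2/4\ge v^*+\alpha\varrho^2/4.$$
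By upper semicontinuity, a positive margin persists if the cylinder is prolonged slightly beyond $t_0$.

Take $\kappa$ small, and compare $u^\varepsilon$ with $V^+(\cdot-t_0)$ on the prolonged cylinder. This gives
$$v^*(t_0,x_0)\le z(t_0,x_0)-\alpha\varrho^2/4+\kappa,$$
a contradiction. Hence $v^*<z$.

We may take $z=\tilde v+\kappa e^{Ct}$, where $\tilde v$ solves (1.4) with smooth data slightly above $v_0$. It follows that $v^*\le v$. The same argument with $V^-$ shows that the lower limit of $v^\varepsilon$ is at least $v$. So $v^\varepsilon\to v$ uniformly on $[0,T]\times\Lambda$, which is (1.5).

For (1.6), choose finitely many smooth functions $h$ such that each $v(t)$, $t\le T$, is uniformly within $\kappa$ of one of them. By (1.5) and Lemma 1.3(3), with high probability,
$$\Phi[h-3\kappa]\le u^\varepsilon(t)\le\Phi[h+3\kappa]$$
for the corresponding $h$. Let $F$ be continuous and nondecreasing, of polynomial growth, and let $k\ge0$ be smooth. Then (2.18) bounds $\langle F(u^\varepsilon(t)-h),k\rangle$ from both sides. We take $F(y)=y$, $F(y)=y_+^q$ and $F(y)=-y_-^q$, and let $\kappa\to0$. This proves (1.6). ∎

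## A Technical elliptic lemma

Gradient estimates for weights whose logarithm is small in BMO appear in [BDGP]. We need a lattice version with scale-critical power weights. We derive it by the conjugation argument of [CRW].

For $y\in\Lambda$ write
$$r=\varepsilon+|\cdot-y|,\qquad\|X\|_{s,y}^s=\frac1N\int|X|^s\,r^{-4}.$$
The underlying measure has total mass comparable to one.

**Lemma A.1.** *There is an absolute constant $\delta>0$ with the following property. Let $\|\rho\|_*\le4\delta$ and $\psi=e^\rho$, and suppose that*
$$\mathcal L\varphi=D^*(\psi^2F)+\psi^2J.$$
*Then, with absolute constants,*
$$\|D\varphi\|_s\lesssim\|F\|_s+\|J\|_s\qquad(s=5,6),\tag{A.1}$$
$$\|rD\varphi\|_{s,y}\lesssim\|rF\|_{s,y}+\|r^2J\|_{s,y}\qquad(3/2\le s\le2),\tag{A.2}$$
$$|\varphi(y)|\lesssim N\,\|rD\varphi\|_{s,y}\qquad(s\ge1).\tag{A.3}$$
*If $F=0$, then*
$$\|\varphi\|_*+\sup_y\|D\varphi/r\|_2+N^{-1/2}\|\varphi\|_\infty\lesssim\|J\|_2.\tag{A.4}$$

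*Proof.* On a doubling metric measure space, the maximal operator $\mathcal M$ and Calderón–Zygmund operators are bounded on $L^s(\mathsf w)$ for $1<s<\infty$ and every Muckenhoupt weight $\mathsf w\in A_s$. The bounds depend only on $s$, the structural constants and the $A_s$ characteristic [Cal, AV]. This applies, uniformly in $\varepsilon$, to the orthogonal projection $P=DGD^*$.

We use the weights $\mathsf w=r^\alpha$, with $\alpha$ in a compact subset of $(-4,4(s-1))$. A power of $\mathsf w$ slightly larger than one is still in $A_s$. By (2.1) and Hölder's inequality, $\mathsf w\psi^q$ is therefore uniformly in $A_s$ for $|q|\le c/\delta$.

Thus $z\mapsto\psi^{-z}P\psi^z$ is a bounded analytic family of operators on $L^s(\mathsf w)$ for $|z|\le c'/\delta$. Cauchy's estimate shows that $P_\psi:=\psi^{-2}P\psi^2$ satisfies $\|P_\psi-P\|\lesssim\delta$ on this space.

By (2.1), $\mathsf c=\psi^2(1+O(\delta))$. So the equation can be written as
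$$D^*(\psi^2D\varphi)=D^*(\psi^2\tilde F)+\psi^2\tilde J,\qquad|\tilde F-F|\lesssim\delta|D\varphi|,\quad\tilde J=J+(1-\psi^{-1})\varphi.$$
We apply $\psi^{-2}DG$ and use $PD\varphi=D\varphi$, to get
$$D\varphi=(P-P_\psi)D\varphi+P_\psi\tilde F+\psi^{-2}DG(\psi^2\tilde J).\tag{A.5}$$

For (A.1) take $\mathsf w=1$. We have $|DGX|\lesssim\mathcal MX$, and
$$\|(1-\psi^{-1})\varphi\|_s\lesssim\delta\|\varphi\|_\infty\lesssim\delta\|D\varphi\|_s.$$
All terms on the right of (A.5) that contain $\varphi$ are therefore absorbed.

For (A.2) take $\mathsf w=r^{s-4}$. Split the convolution $DGX(x)$ at distance $4r(x)$ from $x$, and sum over dyadic annuli. This gives
$$r|DGX|\lesssim r^2\mathcal MX+r^{1/2}\mathcal M(r^{3/2}X).$$
The weights $r^{2s-4}\psi^{-2s}$ and $r^{s/2-4}\psi^{-2s}$ are uniformly in $A_s$. Hence
$$\|r\psi^{-2}DG(\psi^2\tilde J)\|_{s,y}\lesssim\|r^2\tilde J\|_{s,y}.$$
With $1/s^*=1/s-1/4$, the Hölder and Sobolev inequalities give
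$$\|r^2(1-\psi^{-1})\varphi\|_{s,y}\lesssim N^{-1/s}\|r^{-2/3}\|_5\,\|1-\psi^{-1}\|_{20}\,\|\varphi\|_{s^*}\lesssim\delta N^{-1/s}\|D\varphi\|_s\lesssim\delta\|rD\varphi\|_{s,y}.$$
Absorbing again proves (A.2).

The estimate (A.3) follows from
$$|\varphi(y)|=|\langle DG(\cdot-y),D\varphi\rangle|\lesssim\int r^{-3}|D\varphi|.$$

If $F=0$, the case $s=2$ of (A.2) reads $\|D\varphi/r\|_2\lesssim\|J\|_2$. Together with (A.3), this bounds $\|\varphi\|_\infty$. For a cube $Q\ni y$ of side $\varrho$, the Poincaré inequality gives
$$|\varphi-\varphi_Q|_Q\lesssim\varrho^{-1}\|\nabla\varphi\|_{L^2(Q)}\lesssim\|D\varphi/r\|_2.$$
Also $|\varphi_\Lambda|\lesssim\|D\varphi/r\|_2$. This proves (A.4). ∎
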